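\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\def\Ric{\operatorname{Ric}}
\def\Rm{\operatorname{Rm}}
\def\Scal{\operatorname{Scal}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\tr{\operatorname{tr}}
\def\ad{\operatorname{ad}}
\def\id{\operatorname{id}}
\def\e{\varepsilon}
\def\heat{(\partial_t-\Delta)}
\numberwithin{equation}{section}

\begin{document}

\title[Ancient solutions with weakly PIC]{Four-dimensional Ancient Solutions and a Hamilton--Ivey Estimate under Nonnegative Isotropic Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every complete four-dimensional ancient Ricci flow with nonnegative isotropic curvature has nonnegative curvature operator. This follows from a Hamilton--Ivey estimate, with absolute constants, valid on every complete four-dimensional Ricci flow with nonnegative isotropic curvature. No curvature bound, noncollapsing or uniform pinching is assumed.
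\end{abstract}

\maketitle

\section{Introduction}

For an orthonormal four-frame on a Riemannian manifold $M^n$ and $\lambda\in[0,1]$, put
$$
I_\lambda=R_{1313}+\lambda^2R_{1414}+R_{2323}+\lambda^2R_{2424}-2\lambda R_{1234}.
$$
The number $I_1$ is the {\it isotropic curvature} of Micallef and Moore \cite{MM}. One says that $M$ has PIC if $I_1>0$ on all frames, {\it weakly PIC} if $I_1\ge0$ on all frames, and {\it weakly PIC$_1$} if $I_\lambda\ge0$ for all frames and all $\lambda$. On closed manifolds the Ricci flow preserves these conditions \cite{H97, BS, Ng}. The manifold has {\it uniformly PIC} if $I_1\ge\vartheta|\Rm|>0$ for a constant $\vartheta>0$.

The analysis of three-dimensional singularities rests on the Hamilton--Ivey estimate \cite{H95, Ivey}. B.-L. Chen \cite{BChen} localized it and concluded that {\it every complete three-dimensional ancient solution has nonnegative curvature operator}. This fails in dimension four, as Ricci-flat metrics show, and one would like to know which weak curvature conditions restore it. Li and Ni \cite{LN} studied this question without assuming a curvature bound. Extending a lemma of Bamler, Cabezas-Rivas and Wilking \cite{BCW}, they proved that on a complete ancient solution weakly PIC$_1$ improves to nonnegative complex sectional curvature. Under weakly PIC their conclusion is much weaker, namely that the Ricci curvature is $2$-nonnegative. Our first result settles the weakly PIC case in dimension four.

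\begin{theorem}\label{thm:ancient}
Let $(M^4,g(t))_{t\in(-\infty,0)}$ be a complete ancient solution of the Ricci flow with weakly PIC. Then it has nonnegative curvature operator.
\end{theorem}

In dimension four, weakly PIC means that the Weyl operator satisfies $W\le\frac16\Scal\cdot\id$. It puts no algebraic restriction on the traceless Ricci tensor. So the theorem says that, on an ancient solution, the Weyl and scalar curvatures alone decide whether $\Rm\ge0$.

The closest earlier work is that of Cho and Li \cite{CL}, who proved the same conclusion when the solution has uniformly PIC, or is K\"ahler. Under weakly PIC alone they showed that the two diagonal blocks of $\Rm$ are nonnegative, and Cao and Xie \cite{CX} showed that $\Ric$ is $2$-nonnegative. To our knowledge, even $\Ric\ge0$ was not known. Uniformly PIC is a strong restriction: it excludes every solution which has $\mathbb S^2\times\mathbb R^2$, or the product of the cigar with $\mathbb R^2$, among its rescaled limits. Shrinking solitons with weakly PIC were classified in dimension four by Li, Ni and Wang \cite{LNW}.

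Theorem \ref{thm:ancient} is a consequence of the following estimate.

\begin{theorem}\label{thm:HI}
There is an absolute constant $C_*$ with the following property. Let $(M^4,g(t))_{t\in(0,T)}$ be a complete Ricci flow with weakly PIC, and let $\delta\in(0,1]$. Then

(i) for every orthonormal frame and every $\lambda\in[0,1]$,
$$
I_\lambda\ge-(1-\lambda^2)\Big(\delta\,(\Ric_{11}+\Ric_{22})+\frac{e^{C_*/\delta}}{t}\Big);
$$

(ii) the curvature operator satisfies
$$
\Rm\ge-\Big(\delta\Scal+\frac{\exp(e^{C_*/\delta})}{t}\Big)\id .
$$
\end{theorem}

Lemma \ref{lem:first} below gives $\Ric_{11}+\Ric_{22}\le\Scal+2/t$. Taking $\lambda=0$ in (i) and optimizing in $\delta$, we therefore obtain
$$
\Ric\ge-C\Big(\frac{\Scal}{\log(2+t\Scal)}+\frac1t\Big)g
$$
with an absolute constant $C$. This is the rate of the three-dimensional estimate, and the one seen in the neckpinches of Angenent and Knopf \cite{AK}.

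For closed four-manifolds with PIC, a pinching estimate was proved by Hamilton \cite{H97}. It underlies the classification in \cite{CZ, CTZ}. Its higher-dimensional analogues are due to Brendle \cite{Br}, Z. Chen \cite{ZChen}, Cho \cite{Cho}, and Brendle and Tsiamis \cite{BT}. These estimates start from strict positivity of the isotropic curvature, and their constants depend on the initial metric. Theorem \ref{thm:HI} holds on the closed cone, with constants that are the same for all flows.

By Theorem \ref{thm:ancient}, the theory of ancient solutions with nonnegative curvature operator now applies under weakly PIC. Some consequences for topology, solitons and type-I solutions are collected in Section 6.

The new ingredient is the family of inequalities in (i). There the failure of PIC$_1$ is measured against the Ricci curvature of the plane $e_1\wedge e_2$, rather than against the scalar curvature. With this choice, the terms of first order in $\delta$ cancel in the evolution at a point of equality. Section 3 shows that what remains is positive. The localization in Section 2 follows ideas of Perelman \cite{Perelman} and B.-L. Chen \cite{BChen}, also used in \cite{LN, CL}. The step from (i) to (ii) is a quantitative variant of the argument of \cite{BCW, LN}, which is based on Wilking's Lie algebraic method \cite{Wilking}.

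The proof uses the splitting of $\mathfrak{so}(4)$. We have not been able to extend it to $n\ge5$, and we leave open whether an ancient solution with weakly PIC has nonnegative complex sectional curvature in those dimensions.

\section{Weakly PIC flows in dimension four}

Let $R=2\Rm$, where $\Rm=\id$ on the unit sphere. With respect to a local orientation, $\Lambda^2=\Lambda^+\oplus\Lambda^-$ and
$$
R=\begin{pmatrix}A&B\\B^t&C\end{pmatrix},\qquad S:=\tr A=\tr C=\tfrac12\Scal .
$$
Both $\Lambda^\pm$ are oriented by their Lie brackets. After Uhlenbeck's trick, $\heat R=\mathcal Q(R)=R^2+R^\#$. A dot will denote the derivative along the ODE $\dot R=\mathcal Q(R)$. By \cite{H86},
\begin{equation}\label{eq:ode}
\dot A=A^2+BB^t+2A^\#,\quad \dot B=AB+BC+2B^\#,\quad \dot C=C^2+B^tB+2C^\#,
\end{equation}
where $\#$ is the matrix of cofactors in oriented orthonormal bases. It follows that $\dot S=S^2+\tr(BB^t)\ge0$, and that for $\eta\in\mathbb R$
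\begin{equation}\label{eq:shift}
\mathcal Q(R+\eta\id)-\mathcal Q(R)=(2\eta S+3\eta^2)\id+2\eta\begin{pmatrix}0&B\\B^t&0\end{pmatrix}.
\end{equation}
Weakly PIC means that $A$ and $C$ are $2$-nonnegative, or equivalently that $A\le S\id$ and $C\le S\id$. It implies $S\ge0$. We write $\|\cdot\|$ for the operator norm.

From now on, a {\it frame} is a pair of oriented orthonormal bases $\{\varphi_j\}$ of $\Lambda^+$ and $\{\psi_j\}$ of $\Lambda^-$. Put $u=(\varphi_1+i\varphi_2)/\sqrt2$ and $v=(\psi_1+i\psi_2)/\sqrt2$, extend $A,B,C$ to complex bilinear forms, and define
\begin{align*}
a&=A(u,\bar u),&a_3&=A(\varphi_3,\varphi_3),&\alpha&=A(u,\varphi_3),&p&=B(u,\psi_3),\\
c&=C(v,\bar v),&c_3&=C(\psi_3,\psi_3),&\gamma&=C(v,\psi_3),&q&=B(\varphi_3,v),\\
b&=B(u,\bar v),&b_3&=B(\varphi_3,\psi_3),&r&=S+b_3.
\end{align*}
Thus $S=2a+a_3=2c+c_3$. For complex numbers we write $\langle z,w\rangle=\Re(z\bar w)$.

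\begin{lemma}\label{lem:ode}
In a fixed frame,
\begin{align*}
\dot a&=a^2+|b|^2+2aa_3+|p|^2-|\alpha|^2+|A(u,u)|^2+|B(u,v)|^2,\\
\dot c&=c^2+|b|^2+2cc_3+|q|^2-|\gamma|^2+|C(v,v)|^2+|B(u,v)|^2,\\
\Re\dot b&=(a+c+2b_3)\Re b+\langle\alpha,q\rangle+\langle\gamma,p\rangle-2\langle p,q\rangle\\
&\qquad+\langle A(u,u)+C(v,v),B(u,v)\rangle,\\
\dot r&=r^2-2(a+c)b_3+4|b|^2+2\langle p,p+\alpha\rangle+2\langle q,q+\gamma\rangle.
\end{align*}
\end{lemma}

\begin{proof}
Expand the products in \eqref{eq:ode} in the bases $\{u,\bar u,\varphi_3\}$ and $\{v,\bar v,\psi_3\}$. The first three formulas follow from
$$
A^\#(u,\bar u)=aa_3-|\alpha|^2,\quad C^\#(v,\bar v)=cc_3-|\gamma|^2,\quad \Re B^\#(u,\bar v)=b_3\Re b-\langle p,q\rangle .
$$
For the last one, use $a_3+c_3=2S-2(a+c)$ and add
\begin{align*}
\dot S&=S^2+b_3^2+2\big(|b|^2+|B(u,v)|^2+|p|^2+|q|^2\big),\\
\dot b_3&=(a_3+c_3)b_3+2\langle\alpha,p\rangle+2\langle\gamma,q\rangle+2\big(|b|^2-|B(u,v)|^2\big).\qedhere
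\end{align*}
\end{proof}

Next we set up the maximum principle. Let $g(t)$ be as in Theorem \ref{thm:HI}, and fix $o\in M$ and $0<t_0<t_1<T$. The function $d_t(o,x)$ is continuous and proper on $M\times[t_0,t_1]$, since the metrics are complete and depend smoothly on $t$. Choose $r_0>0$ so small that $\Ric\le3r_0^{-2}$ on $B_t(o,r_0)$ for all $t\in[t_0,t_1]$. By Lemma 8.3 of \cite{Perelman}, $\heat d_t\ge-5/r_0$ outside these balls, in the barrier sense.

Let $\chi$ be a smooth function with $0\le\chi'\le1$, which is constant on $[0,2r_0]$ and satisfies $\chi(s)=s$ for large $s$. For a large constant $C_1$, the function $\varrho=\chi(d_t)+C_1(t-t_0)$ has at each point a smooth upper barrier $\tilde\varrho$ with $\heat\tilde\varrho\ge0$ and $|\nabla\tilde\varrho|\le1$ at that point. For large $\ell$ define
$$
\kappa=\frac2{t-t_0}+\frac{12}{(\ell-\varrho)^2}\qquad\text{on}\quad\Omega=\{t_0<t\le t_1,\ \varrho<\ell\}.
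$$
In the sense of upper barriers,
\begin{equation}\label{eq:kappa}
\heat\kappa\ge-\frac2{(t-t_0)^2}-\frac{72}{(\ell-\varrho)^4}\ge-\frac12\kappa^2 .
\end{equation}

The curvature is bounded on $\Omega$, and the sublevel sets of $\kappa$ are compact. Consider a continuous function on $\Omega$, or on a bundle over $\Omega$ with compact fibers, which is positive wherever $\kappa$ is large. Either it is positive everywhere, or it has a zero at a first time. At such a {\it first zero} we extend the frame or vector by radial parallel transport, independently of $t$. Any smooth upper barrier $f$ for the resulting function on space-time then has $\heat f\le0$ at that point.

All estimates will be proved on $\Omega$ in terms of $\kappa$. Letting $\ell\to\infty$ and then $t_0\to0$ replaces $\kappa$ by $2/t$. For ancient solutions the following lemma is contained in \cite{CL} and \cite{CX}.

\begin{lemma}\label{lem:first}
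On $\Omega$,
\begin{equation}\label{eq:first}
A\ge-\kappa\id,\qquad C\ge-\kappa\id,\qquad\|B\|\le S+\kappa .
\end{equation}
\end{lemma}

\begin{proof}
At a first zero of $A(\varphi,\varphi)+\kappa$, where $|\varphi|=1$, the other two eigenvalues of $A$ are positive by weakly PIC. Hence $\dot A(\varphi,\varphi)\ge\kappa^2$, which together with \eqref{eq:kappa} is a contradiction. The same argument applies to $C$.

At a first zero of $r+\kappa$ the frame minimizes $b_3$, so $p=q=0$. Also $b_3=-S-\kappa<0$ and $a+c\ge0$. Lemma \ref{lem:ode} gives $\dot r\ge\kappa^2$, again a contradiction. The minimum of $r$ over all frames is $S-\|B\|$.
\end{proof}

\section{An algebraic inequality}

The following proposition is the main step of the proof.

\begin{proposition}\label{prop:key}
There is an absolute constant $\beta>0$ with the following property. Let $\kappa>0$, $\delta\in(0,1]$ and $\e\ge0$. Let $R$ be an algebraic curvature operator with PIC which satisfies \eqref{eq:first}. Suppose that
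\begin{equation}\label{eq:cone}
\sqrt{ac}-|b|+\delta r+\e\ge0
\end{equation}
for all frames, with equality at a frame where $b>0$ and $m:=\delta r+\e\ge2\kappa$. Fix this frame and the number $x=\sqrt{a/c}$, and consider the linear function of the curvature operator
$$
F=\tfrac12\big(x^{-1}a+xc\big)-\Re b+\delta r .
$$
Then

(1) $\dot F+\e r\ge2\delta m^2$;

(2) if $\e\le\delta r$, then $\dot F+\e r\ge\beta m^2$.
\end{proposition}

In the rest of this section we assume the hypotheses of the proposition and work in the given frame. Put
$$
h=\sqrt{ac},\qquad K=\frac{a_3+c_3}2,\qquad\nu=\frac{x+x^{-1}}2,\qquad\mu=\delta\nu .
$$
Then $\nu\ge1$, and
\begin{equation}\label{eq:basic}
a=hx,\qquad c=h/x,\qquad b=h+m,\qquad S=K+2h\nu .
\end{equation}
Rescale the off-diagonal entries by
$$
P=p/\sqrt x,\qquad Q=\sqrt x\,q,\qquad\hat\alpha=\alpha/\sqrt x,\qquad\hat\gamma=\sqrt x\,\gamma,
$$
and set
$$
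U=Q-P,\qquad V=Q+P,\qquad D=\hat\alpha-\hat\gamma,\qquad G=\hat\alpha+\hat\gamma .
$$

\begin{lemma}\label{lem:var}
We have
\begin{equation}\label{eq:var1}
\hat\alpha=Q+2\delta xP,\qquad\hat\gamma=P+2\delta x^{-1}Q,
\end{equation}
and
\begin{equation}\label{eq:var2}
L:=K-(1+2\mu)b_3+\nu m+2\delta b\ \ge\ L_0:=\frac{|D|^2}{4h}+\frac{|U|^2}{4b}.
\end{equation}
\end{lemma}

\begin{proof}
The given frame minimizes $\sqrt{ac}-|b|+\delta b_3$, and this function is smooth near it. For $\xi\in\mathbb C$, rotate $\Lambda^+$ by the one-parameter group whose generator sends $u$ to $\xi\varphi_3$ and $\varphi_3$ to $-\bar\xi u-\xi\bar u$. Rotate $\Lambda^-$ in the same way with a parameter $\xi'$. Then
\begin{align*}
u(s)&=u+s\xi\varphi_3-\tfrac12s^2(|\xi|^2u+\xi^2\bar u)+O(s^3),\\
\varphi_3(s)&=\varphi_3-s(\bar\xi u+\xi\bar u)-s^2|\xi|^2\varphi_3+O(s^3).
\end{align*}
Denote the coefficient of $s^j$ by a superscript $(j)$. We find
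\begin{gather*}
a^{(1)}=2\langle\xi,\alpha\rangle,\qquad c^{(1)}=2\langle\xi',\gamma\rangle,\\
b^{(1)}=\xi\bar q+\bar\xi'p,\qquad b_3^{(1)}=-2\langle\xi,p\rangle-2\langle\xi',q\rangle .
\end{gather*}
The first variation vanishes, so $\alpha/x=q+2\delta p$ and $x\gamma=p+2\delta q$. This is \eqref{eq:var1}.

Now take $\xi=\sqrt x\,e^{i\vartheta}$ and $\xi'=e^{i\vartheta}/\sqrt x$. The second variation gives
$$
\frac{a^{(2)}}{2x}+\frac{xc^{(2)}}2-\Re b^{(2)}+\delta b_3^{(2)}\ \ge\
\frac h8\Big(\frac{a^{(1)}}a-\frac{c^{(1)}}c\Big)^2+\frac{(\Im b^{(1)})^2}{2b}.
$$
The right side equals $\frac1{2h}(\Re(e^{-i\vartheta}D))^2+\frac1{2b}(\Im(e^{-i\vartheta}U))^2$, whose mean over $\vartheta$ is $L_0$. The means of $a^{(2)}$, $c^{(2)}$, $b^{(2)}$ and $b_3^{(2)}$ are, respectively,
$$
x(a_3-a),\qquad x^{-1}(c_3-c),\qquad b_3-\nu b,\qquad 2b-2\nu b_3 .
$$
By \eqref{eq:basic}, the mean of the left side is $L$.
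\end{proof}

\begin{lemma}\label{lem:K}
We have $K+\kappa\ge K_0:=\dfrac{|D|^2+|G|^2}{4h}$.
\end{lemma}

\begin{proof}
We claim that $|\alpha|^2\le a(a_3+\kappa)$. Rotating $\varphi_1,\varphi_2$ changes neither side, so we may assume $A_{23}=0$. Then $2|\alpha|^2=A_{13}^2$ and $2a=A_{11}+A_{22}$. The inequalities $S\id-A\ge0$ and $A+\kappa\id\ge0$ give
$$
A_{13}^2\le2a(a_3+A_{22}),\qquad A_{13}^2\le(2a+\kappa-A_{22})(a_3+\kappa).
$$
The first proves the claim if $A_{22}\le\kappa$, and the second if $A_{22}\ge\kappa$. Thus $|\hat\alpha|^2\le h(a_3+\kappa)$, and likewise $|\hat\gamma|^2\le h(c_3+\kappa)$. Now add these two inequalities.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
{\it Step 1: computing $\dot F$.} We sort the terms given by Lemma \ref{lem:ode} into three groups. Those containing $A(u,u)$, $B(u,v)$ or $C(v,v)$ add up to
$$
\frac1{2x}\big|A(u,u)-xB(u,v)\big|^2+\frac x2\big|C(v,v)-x^{-1}B(u,v)\big|^2\ge0 .
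$$

By \eqref{eq:var1}, those containing $p,q,\alpha,\gamma$ add up to
\begin{align*}
&\tfrac12\big(|P|^2+|Q|^2-|\hat\alpha|^2-|\hat\gamma|^2\big)-\langle\hat\alpha,Q\rangle-\langle\hat\gamma,P\rangle+2\langle P,Q\rangle\\
&\qquad+\langle\hat\alpha-Q,P+\hat\alpha\rangle+\langle\hat\gamma-P,Q+\hat\gamma\rangle\\
&=\tfrac12|\hat\alpha-Q|^2+\tfrac12|\hat\gamma-P|^2-\langle U,D\rangle
=\tfrac14\big(|y|^2+|z|^2\big)-\langle U,D\rangle,
\end{align*}
where $y:=D-U$ and $z:=G-V$.

The remaining terms add up to
$$
\nu m^2+2hK-2bb_3+\delta\big(r^2-4h\nu b_3+4b^2\big).
$$
Since $\delta r^2=m(K+2h\nu+b_3)-\e r$ and $h+b=2h+m=2b-m$, this equals
$$
(h+b)(K+\nu m-b_3)-4\mu hb_3+4\delta b^2-\e r=(h+b)L+2\mu mb_3+2\delta bm-\e r .
$$

Put $\theta=2\mu/(1+2\mu)\in(0,1)$. By the definition of $L$,
$$
2\mu b_3=\theta\,(K-L+\nu m+2\delta b).
$$
After this substitution the coefficient of $L$ is $h+b-\theta m>0$, so we may replace $L$ by $L_0$. With $Z:=K+\kappa-K_0\ge0$ we arrive at
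\begin{equation}\label{eq:main}
\dot F+\e r\ \ge\ 2\delta bm+\theta m(\nu m-\kappa)+\theta mZ+E,
\end{equation}
where
$$
E=(h+b-\theta m)L_0+\theta mK_0+\tfrac14\big(|y|^2+|z|^2\big)-\langle U,D\rangle .
$$

{\it Step 2: $E$ is nonnegative.} Expanding the squares shows that
$$
4(h+b)L_0-4\langle U,D\rangle=|y|^2+\frac{|bD-hU|^2}{hb}.
$$
Moreover $bD-hU=b(X+y)$ with $X:=mU/b$. Therefore
\begin{align*}
4E&=\frac bh|X+y|^2+2|y|^2+|z|^2+\theta m\Big(\frac{|G|^2}h-\frac{|U|^2}b\Big)\\
&=\frac mh|X+y|^2+\frac{\theta m^2}{hb}|G|^2+|X+y|^2+2|y|^2+|z|^2+\frac{\theta m}b\big(|G|^2-|U|^2\big).
\end{align*}
Let $\tau=(x-x^{-1})/(x+x^{-1})\in(-1,1)$ and $Y=2\mu(1-\tau^2)U$. By \eqref{eq:var1}, $y=2\mu(\tau V-U)$ and $z=2\mu(V-\tau U)$. Eliminating $V$, we get
\begin{equation}\label{eq:rel}
y=\tau z-Y,\qquad G=\tau U+z/\theta .
\end{equation}
As $\theta\le2\mu$, it follows that
$$
\frac{\theta m}b\big(|G|^2-|U|^2\big)\ge-\langle X,Y\rangle+2\langle X,\tau z\rangle+\frac{m}{\theta b}|z|^2 .
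$$
We also have $|z|\ge|\tau z|$, and the identity
\begin{multline*}
|X+\tau z-Y|^2+2|\tau z-Y|^2+|\tau z|^2-\langle X,Y\rangle+2\langle X,\tau z\rangle\\
=\big|X+2\tau z-\tfrac32Y\big|^2+\tfrac34|Y|^2 .
\end{multline*}
Together these give
\begin{equation}\label{eq:squares}
4E\ \ge\ \frac mh|X+y|^2+\frac{\theta m^2}{hb}|G|^2+\frac m{\theta b}|z|^2+\big|X+2\tau z-\tfrac32Y\big|^2+\tfrac34|Y|^2 .
\end{equation}
So all four terms on the right of \eqref{eq:main} are nonnegative. Since $b\ge m$, part (1) follows.

{\it Step 3: proof of (2).} Suppose that $\e\le\delta r$ and $\dot F+\e r<\beta m^2$, with $\beta\le\frac14$. We show that this is impossible for small $\beta$, by bounding $K_0$ from both sides. The symbol $\lesssim$ means an inequality up to an absolute factor.

Put $\rho=m/\delta$, so that $r\le\rho\le2r$. Each term on the right of \eqref{eq:main} is at most $\beta m^2$. As $m\ge2\kappa$, the second term gives $\theta\le2\beta\le\frac12$, and hence $\delta\nu\le\theta\le2\delta\nu$. In particular $m/\theta\le\rho$ and $\nu m\le\rho$. The first and third terms then give
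$$
\kappa\le b\le\beta\rho,\qquad Z\le\beta\rho .
$$

Since $a_3,c_3\ge-\kappa$ and $a_3-c_3=2(c-a)$, we have $K+\kappa\ge|a-c|\ge2h(\nu-1)$. By \eqref{eq:first}, $r\le2S+\kappa=2K+4h\nu+\kappa$. As $K+\kappa=K_0+Z$, these imply $\rho+h\nu\lesssim K_0+\beta\rho$. Using $b\nu\le h\nu+\rho$, we conclude that for small $\beta$
\begin{equation}\label{eq:lower}
\rho+b\nu\lesssim K_0 .
\end{equation}

For the upper bound put $\Gamma=1+b\nu/\rho$, so that $\theta b\le2m\Gamma$. From $E\le\beta m^2$ and \eqref{eq:squares} we get $|z|^2\lesssim\beta\theta bm$ and $|Y|^2\lesssim\beta m^2$. Then \eqref{eq:rel} and \eqref{eq:squares} give
$$
|X|^2+|y|^2+\frac bh|X+y|^2\lesssim\beta m^2\Gamma .
$$
Hence $|U|^2/b=b|X|^2/m^2\lesssim\beta b\Gamma$. Using \eqref{eq:rel} and \eqref{eq:squares} once more,
$$
\frac{|G|^2}h=\frac{|G|^2}b+\frac{m|G|^2}{hb}\lesssim\frac{|U|^2}b+\frac{|z|^2}{\theta^2b}+\frac{\beta m}\theta\lesssim\beta(b\Gamma+\rho).
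$$
Finally $mD=b(X+y)-hy$, so
$$
\frac{|D|^2}h\lesssim\frac b{m^2}\cdot\frac bh|X+y|^2+\frac h{m^2}|y|^2\lesssim\beta b\Gamma .
$$
Since $b\le\rho$, we obtain $K_0\lesssim\beta(\rho+b\nu)$. This contradicts \eqref{eq:lower} if $\beta$ is a sufficiently small absolute constant.
\end{proof}

\section{Pinching towards weakly PIC$_1$}

Fix $C_0\ge2$ with $C_0>2/\beta$. In this section and the next, $\Omega$ and $\kappa$ are as in Section 2.

\begin{proposition}\label{prop:pic1}
On $\Omega$, for every frame and every $\delta\in(0,1]$,
$$
|b|\le\sqrt{ac}+\delta r+e^{C_0/\delta}\kappa .
$$
\end{proposition}

\begin{proof}
We first make the isotropic curvature strictly positive. Let $\eta=\eta_0e^{Nt}$, where $N\ge3+2\sup_\Omega(S+\|B\|)$, and $\eta_0>0$ is so small that $\eta\le1$ on $\Omega$. The operator $R+\eta\id$ has PIC and satisfies \eqref{eq:first}. It suffices to prove the inequality for this operator and then let $\eta_0\to0$. So we rename it $R$. By \eqref{eq:shift},
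\begin{equation}\label{eq:super}
\heat R\ge\mathcal Q(R).
\end{equation}

On the bundle of frames over $\Omega$ consider the continuous function
$$
\Psi=\sqrt{ac}-|b|+\min_{0<\delta\le1}\big(\delta r+e^{C_0/\delta}\kappa\big).
$$
It is positive where $\kappa$ is large. Suppose that it has a first zero. Let $\delta$ realize the minimum there, and put $\e=e^{C_0/\delta}\kappa$ and $m=\delta r+\e$. Since $\e\ge4\kappa$ and $r\ge-\kappa$, we have $m\ge\frac34\e\ge2\kappa$. Rotating $\varphi_1,\varphi_2$ changes the argument of $b$ and leaves $a,c,r$ unchanged, so we may assume $b>0$. At this point \eqref{eq:cone} holds for all frames, so Proposition \ref{prop:key} applies.

Keep $x$ and $\delta$ fixed. Then $F+e^{C_0/\delta}\kappa\ge\Psi$, with equality at the first zero. The linear function $F$ is nonnegative on nonnegative curvature operators, since for these $|b|\le\sqrt{ac}$ and $r\ge\frac12(a_3+c_3)+b_3\ge0$. By \eqref{eq:super} and \eqref{eq:kappa},
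\begin{equation}\label{eq:contact}
0\ge\dot F-\tfrac12\e\kappa .
\end{equation}

Case 1: $\delta=1$. Then $m=r+\e$, so $\e r\le\frac14m^2$. Also $\frac12\e\kappa\le\frac13m^2$. Part (1) of Proposition \ref{prop:key} contradicts \eqref{eq:contact}.

Case 2: $\delta<1$. Differentiating in $\delta$ gives $\delta^2r=C_0\e$. Hence $r>0$ and $\e\le\delta r/C_0\le m/C_0$. It follows that
$$
\e r+\tfrac12\e\kappa\le\frac{\delta^2r^2}{C_0}+\e^2\le\frac{2m^2}{C_0}<\beta m^2 .
$$
Now part (2) of Proposition \ref{prop:key} contradicts \eqref{eq:contact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HI} (i)]
Given $e_1,\dots,e_4$, use the orientation they define and take the frame with
$$
u=\tfrac12(e_1+ie_2)\wedge(e_3+ie_4),\qquad v=\tfrac12(e_1+ie_2)\wedge(e_3-ie_4).
$$
The reflection $e_4\mapsto-e_4$ preserves the Lie bracket and sends $u$ to $v$, so it sends $\varphi_3$ to $\psi_3$. Thus, up to a common sign, $\sqrt2\varphi_3=e_1\wedge e_2+e_3\wedge e_4$ and $\sqrt2\psi_3=e_1\wedge e_2-e_3\wedge e_4$. Hence
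$$
r=\tfrac12\Scal+R_{1212}-R_{3434}=\Ric_{11}+\Ric_{22}.
$$
We have $I_\lambda=\Rm(\zeta,\bar\zeta)$ for $\zeta=(e_1+ie_2)\wedge(e_3+i\lambda e_4)=(1+\lambda)u+(1-\lambda)v$. So
$$
I_\lambda=\tfrac12(1+\lambda)^2a+\tfrac12(1-\lambda)^2c+(1-\lambda^2)\Re b\ge(1-\lambda^2)\big(\sqrt{ac}-|b|\big).
$$
Apply Proposition \ref{prop:pic1} and let $\kappa\to2/t$.
\end{proof}

\section{Pinching towards nonnegative curvature operator}

Let $(\cdot,\cdot)$ be the complex bilinear extension of the inner product on $\Lambda^2$. For a complex two-form $\zeta=\zeta^++\zeta^-$ put
$$
\sigma(\zeta)=|(\zeta^+,\zeta^+)|+|(\zeta^-,\zeta^-)|\le|\zeta|^2 .
$$
This function is invariant under the adjoint action of $\mathsf{SO}(4,\mathbb C)$. We need the following observation of Wilking \cite{Wilking}, whose short proof we recall.

\begin{lemma}[Wilking]\label{lem:wilking}
Let $R$ be an algebraic curvature operator. If $\zeta$ minimizes $R(\zeta,\bar\zeta)$ on its adjoint orbit, then $R^\#(\zeta,\bar\zeta)\ge0$.
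\end{lemma}

\begin{proof}
Add the second variations in the directions $\xi$ and $i\xi$ of $\mathfrak{so}(4,\mathbb C)$. This shows that the Hermitian form of $R$ is nonnegative on the image of $\ad_\zeta$. As $R$ is real, the same holds on the image of $\ad_\zeta^*=-\ad_{\bar\zeta}$. So $\ad_\zeta R\ad_\zeta^*$ is a nonnegative operator, and $R$ is nonnegative on its image. Finally, $R^\#(\zeta,\bar\zeta)$ is a positive multiple of $\tr(R\ad_\zeta R\ad_\zeta^*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HI} (ii)]
Fix $\delta'\in(0,1]$ and put
$$
w=2\delta'S+\big(e^{C_0/\delta'}+2\big)\kappa .
$$
Then $w\ge4\kappa$ and $\heat w\ge-\frac12\kappa w$. If $\sigma(\zeta)=0$, then $\zeta^+$ and $\zeta^-$ are multiples of $u$ and $v$ for some frame. Proposition \ref{prop:pic1} and the bound $r\le2S+\kappa$ therefore give
\begin{equation}\label{eq:null}
R(\zeta,\bar\zeta)\ge-(w-\kappa)|\zeta|^2\qquad\text{whenever }\sigma(\zeta)=0 .
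\end{equation}

For $|\zeta|=1$ consider the continuous function
$$
\Psi(\zeta)=R(\zeta,\bar\zeta)+\inf_{s>0}\big[(sS+\kappa)\sigma(\zeta)+e^{20/s}w\big]\ \ge\ w-\|R\| .
$$
It is positive where $\kappa$ is large. Suppose that it has a first zero, at $\zeta$. By weakly PIC and \eqref{eq:first}, there $4\kappa\le w\le\|R\|\le2S+2\kappa$. So $\kappa\le S$ and $\|R\|\le4S$. By \eqref{eq:null}, $\sigma(\zeta)>0$. Hence the infimum is attained at some $s>0$, and $\eta:=e^{20/s}w$ satisfies
$$
s^2S\sigma(\zeta)=20\eta,\qquad\eta\le\|R\|\le4S .
$$

Put $\hat R=R+\eta\id$ and $k=sS+\kappa$. Then $\hat R(\zeta',\bar\zeta')+k\sigma(\zeta')\ge0$ for all $\zeta'$, with equality at $\zeta$. Since $\sigma$ is invariant, Lemma \ref{lem:wilking} gives $\hat R^\#(\zeta,\bar\zeta)\ge0$.

If $(\zeta^+,\zeta^+)\ne0$, then $\sigma$ is differentiable in $\zeta^+$, and the first variation gives $|(\hat R\zeta)^+|=k|\zeta^+|$. So in any case $|(\hat R\zeta)^+|^2\ge k^2|(\zeta^+,\zeta^+)|$. The same holds for $\zeta^-$. Therefore
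$$
\mathcal Q(\hat R)(\zeta,\bar\zeta)\ge|\hat R\zeta|^2\ge k^2\sigma(\zeta).
$$
By \eqref{eq:shift}, $\|\mathcal Q(\hat R)-\mathcal Q(R)\|\le\eta(2S+3\eta+2\|B\|)\le18\eta S$.

Keeping $s$ fixed gives an upper barrier for $\Psi$. Applying the heat operator to it, we obtain
\begin{align*}
0&\ge\mathcal Q(R)(\zeta,\bar\zeta)-\tfrac12\kappa^2\sigma(\zeta)-\tfrac12\kappa\eta\\
&\ge s^2S^2\sigma(\zeta)-19\eta S=\eta S>0,
\end{align*}
a contradiction.

Thus $R\ge-(sS+\kappa+e^{20/s}w)\id$ on $\Omega$ for every $s>0$. The choice $s=\delta$ and $\delta'=\delta e^{-20/\delta}$ yields
$$
R\ge-\Big(3\delta S+e^{20/\delta}\big(e^{C_0/\delta'}+3\big)\kappa\Big)\id .
$$
Letting $\kappa\to2/t$ proves (ii), for a sufficiently large absolute constant $C_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ancient}]
Apply Theorem \ref{thm:HI} (ii) on the interval $(t_0,0)$, with $t-t_0$ in place of $t$. Let $t_0\to-\infty$, and then let $\delta\to0$.
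\end{proof}

\section{Solitons and type-I ancient solutions}

We finish by combining Theorem \ref{thm:ancient} with known results on nonnegative curvature operator.

\begin{corollary}
Let $(M^4,g(t))_{t\in(-\infty,0]}$ be a complete ancient solution with weakly PIC.

(i) The universal cover of $M$ is diffeomorphic to $\mathbb R^4$, $\mathbb S^2\times\mathbb R^2$, $\mathbb S^3\times\mathbb R$, $\mathbb S^4$, $\mathbb{CP}^2$ or $\mathbb S^2\times\mathbb S^2$.

(ii) If the solution is nonflat and has bounded curvature, then it satisfies Hamilton's matrix Harnack inequality, and its asymptotic volume ratio is zero.

(iii) If the solution is noncollapsed at all scales and $(1+|t|)|\Rm|$ is bounded, then it is a finite quotient of $N^k\times\mathbb R^{4-k}$, where $N$ is a simply connected compact symmetric space.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:ancient}, $\Rm\ge0$. A simply connected open manifold with $\Rm\ge0$ is the isometric product of its soul and a manifold diffeomorphic to a Euclidean space \cite[Theorem 2]{CW}. Closed manifolds of dimension at most four with $\Rm\ge0$ are classified in \cite{H86}. This gives (i). Part (ii) follows from \cite{H93} and \cite[Lemma 4.5]{CW}. Part (iii) is \cite[Theorem 1.2]{YLi}, where nonnegative complex sectional curvature is assumed.
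\end{proof}

A complete gradient steady or shrinking soliton has a complete potential vector field \cite{Zhang}, and so generates a complete ancient solution. Theorem \ref{thm:ancient} therefore gives the following.

\begin{corollary}
A complete four-dimensional gradient steady or shrinking Ricci soliton with weakly PIC has nonnegative curvature operator.
\end{corollary}

For steady solitons this strengthens the results of \cite{CX}. For shrinkers, together with the theorem of Munteanu and Wang \cite{MW}, it gives another proof of the classification in \cite{LNW}.

\end{document}
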